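# A finitely presented soluble group with infinite virtual first Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bridson and Kochloukova proved that finitely presented nilpotent-by-abelian-by-finite groups have finite virtual first Betti number, and conjectured the same for all finitely presented soluble groups. We disprove the conjecture with a torsion-free, residually finite, metabelian-by-metabelian group. In particular, a finitely presented group with infinite virtual first Betti number need not be large. We also extend their theorem to a class containing all finitely presented abelian-by-polycyclic groups.

## 1. Introduction

For a finitely generated group $G$, put
$$\mathrm{vb}_j(G)=\sup\{\dim H_j(S;\mathbb Q): S\le G \text{ of finite index}\}.$$

### Previous results

Bridson and Kochloukova [BK, Theorem A] proved that $\mathrm{vb}_1(G)<\infty$ if $G$ is nilpotent-by-abelian-by-finite and finitely presented, or just of type $\mathrm{FP}_2$. They record that Jaikin-Zapirain also obtained the metabelian case. They deduced the same conclusion for abelian-by-polycyclic groups of type $\mathrm{FP}_3$.

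Kochloukova and Mokari [KM] bounded higher virtual Betti numbers of abelian-by-polycyclic groups under a hypothesis on tensor powers, again assuming $\mathrm{FP}_3$ outside the metabelian case. Mirzaii and Mokari [MM] bounded them for nilpotent-by-abelian groups under a tameness hypothesis. All these theorems concern groups that are nilpotent-by-abelian-by-finite.

To my knowledge, the following two problems have remained open. A group is *large* if a subgroup of finite index maps onto a non-abelian free group.

**Conjecture** [BK]. Every finitely presented soluble group has finite $\mathrm{vb}_1$.

**Question** (Button [Bu]; see also [BK, §1]). Must a finitely presented group with infinite $\mathrm{vb}_1$ be large?

### New results

**Theorem 1.** *There is a finitely presented, torsion-free, residually finite, metabelian-by-metabelian group $G$ such that, for every $n$, some subgroup of finite index in $G$ retracts onto $\mathbb Z^n$. In particular, $\mathrm{vb}_j(G)=\infty$ for every $j\ge1$.*

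Thus the conjecture fails in derived length 4. Soluble groups are not large, so the question has a negative answer.

**Theorem 2.** *Let $E$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $E/N$ is virtually polycyclic. If $H_2(E/N';\mathbb F_2)$ is finite, then $\mathrm{vb}_1(E)<\infty$.*

*In particular, every abelian-by-(virtually polycyclic) group that is finitely presented, or of type $\mathrm{FP}_2$, has finite $\mathrm{vb}_1$.*

Theorem 2 contains [BK, Theorem A]. Indeed, in that setting one may pass to a subgroup of finite index and assume $E/N$ abelian, and then $E/N'$ is finitely presented by [BS, Theorem 5.5]. Theorem 2 also lowers $\mathrm{FP}_3$ to $\mathrm{FP}_2$ in the abelian-by-polycyclic case. Finite generation alone is not enough, as $\mathbb Z\wr\mathbb Z$ shows.

### Method

Our group is $G=C\rtimes Q$. Here $C$ consists of the locally constant functions from a compact $\mathbb F_3$-vector space $X$ to the Hantzsche–Wendt group $M$. The metabelian group $Q$ acts through linear automorphisms of $X$ and through quadratic functions on $X$. Evaluation at periodic points produces the large Betti numbers.

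The main work is finite presentability. Quadratic functions let us act independently on the three level sets of a linear function. The symmetry of the product of two linear functions then lets us derive infinitely many relations from finitely many.

Lemma 4 is a variant of the trick of Baumslag [Ba] and Remeslennikov. Lemma 5 uses the valuation method of Bieri–Strebel and Bieri–Groves [BS, BG]. Controlling a central kernel by $H_2$, as in Proposition 9, is a classical device.

Automorphisms act on the right, and $g^h=h^{-1}gh$. Homology has integer coefficients unless others are shown.

## 2. The ingredients

### 2.1 The Hantzsche–Wendt group

Let
$$M=\langle \alpha,\beta\mid \beta^{-1}\alpha^2\beta=\alpha^{-2},\ \alpha^{-1}\beta^2\alpha=\beta^{-2}\rangle .$$
It is classical that $M$ is torsion-free, is an extension of $\mathbb Z^3$ by $(\mathbb Z/2)^2$, and acts faithfully on $\mathbb R^3$ by
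$$\alpha(x,y,z)=(x+\tfrac12,\ \tfrac12-y,\ -z),\qquad \beta(x,y,z)=(-x,\ y+\tfrac12,\ \tfrac12-z).$$
The element $\delta=(\alpha\beta)^{-1}$ is $(x,y,z)\mapsto(\frac12-x,-y,z+\frac12)$. Conjugation by a cyclic permutation of the coordinates therefore gives an automorphism $\sigma$ of $M$ of order 3, with $\alpha\mapsto\beta\mapsto\delta\mapsto\alpha$. We have
$$H_1(M)\cong(\mathbb Z/4)^2,\qquad H_2(M)=0,\qquad 1+\sigma+\sigma^2=0\ \text{ on }H_1(M).\tag{1}$$
The first statement is read from the presentation. The presentation complex has Euler characteristic 1 and first Betti number 0. Its second homology is therefore zero, and it surjects onto $H_2(M)$. The third statement follows from $\alpha\beta\delta=1$.

**Lemma 3.** *The group $M^3$ is generated by the three subgroups*
$$\Delta_k=\{(m,m^{\sigma^k},m^{\sigma^{2k}}):m\in M\},\qquad k\in\mathbb F_3 .$$

*Proof.* For $\tau=\sigma^{\pm1}$, the elements $m^{-1}m^\tau$ generate a normal subgroup of $M$, and $\tau$ acts trivially on the quotient. By (1), the abelianization of this quotient is killed by 3 and by 4. The quotient is soluble, so it is trivial. Hence the elements $m^{-1}m^\tau$ generate $M$.

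Index the coordinates of $M^3$ by $i\in\mathbb F_3$, and let $J=\langle\Delta_0,\Delta_1,\Delta_2\rangle$. The automorphism $\theta_j=(\sigma^{i-j})_{i}$ of $M^3$ permutes the $\Delta_k$. The elements $h^{-1}h^{\theta_j}$ with $h\in\Delta_0$ therefore generate a subgroup $J_j\le J$. This subgroup is trivial in coordinate $j$ and maps onto $M$ in each other coordinate. If $\{i,j,k\}=\mathbb F_3$, then $[J_j,J_k]$ is the copy of $M'$ in coordinate $i$. So $J\supseteq(M')^3$.

The image of $J$ in $H_1(M)^3$ is the image of the matrix $(\sigma^{ik})_{i,k}$. By (1), the product of this matrix with $(\sigma^{-ik})_{i,k}$ is multiplication by 3, which is invertible on $H_1(M)^3$. Hence $J=M^3$. ∎

### 2.2 A ring

Define polynomials in $\mathbb Z[t]$ by
$$f_1=t,\qquad f_2=t+1,\qquad f_3=f_1f_2+1,\qquad f_4=f_1f_2f_3+1 .$$
They are monic and non-constant, and any two generate the unit ideal. Put
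$$R=\mathbb Z[t,\,1/(f_1f_2f_3f_4)],\qquad \Gamma=\langle f_1,f_2,f_3,f_4\rangle\le R^\times .$$
Then $\Gamma\cong\mathbb Z^4$. By partial fractions, $R$ is additively generated by the elements $t^kf_i^{-j}$ with $j,k\ge0$. In particular, $\Gamma$ generates $R$ additively.

**Lemma 4.** *Let $T$ be an additive subgroup of $R$ containing $1$ and $t$. Suppose that $\gamma^{-1}\in T$ whenever $\gamma\in T\cap\Gamma$. Then $T=R$.*

*Proof.* Note that $1/(t+1)\in T$. Suppose that $1,t,\dots,t^n\in T$, where $n\ge1$. The element $t^{n+1}/(t+1)$ is the sum of an integer polynomial of degree $n$ and $\pm1/(t+1)$, so it lies in $T$. So does its inverse $t^{-n}+t^{-n-1}$. Since $t^{-n}\in T$, we get $t^{-n-1}\in T$, and then $t^{n+1}\in T$.

By induction, $\mathbb Z[t^{\pm1}]\subseteq T$. Thus $T$ contains the elements $t^{-k}f_i^{\,j}$ for $j,k\ge0$, and their inverses generate $R$ additively. ∎

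### 2.3 A metabelian group

Let
$$B=\mathbb Z\oplus R\oplus(R\otimes_{\mathbb Z}R),\qquad Q=B\rtimes\Gamma,$$
where $(n,\,u,\,v\otimes v')^\gamma=(n,\,\gamma u,\,\gamma v\otimes\gamma v')$.

For a non-zero homomorphism $\chi:\Gamma\to\mathbb R$, let $\Gamma_\chi=\{\gamma:\chi(\gamma)\ge0\}$. We use the criterion of Bieri and Strebel ([BS]; see also [BK, §2.1]): *if, for every such $\chi$, the module $B$ is finitely generated over $\mathbb Z\Gamma_\chi$ or over $\mathbb Z\Gamma_{-\chi}$, then $B\rtimes\Gamma$ is finitely presented.*

**Lemma 5.** *The $\mathbb Z\Gamma$-module $B$ is finitely generated, and $Q$ is finitely presented.*

*Proof.* The ring $S=R\otimes R$ is a localization of $\mathbb Z[t_1,t_2]$ at one non-zero element, so it is a finitely generated domain. Fix $\chi\neq0$, and let $S_{\pm}$ be the subring generated by the elements $\gamma\otimes\gamma$ with $\gamma\in\Gamma_{\pm\chi}$. We claim that $S$ is a finitely generated module over $S_+$ or over $S_-$.

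Suppose not. Then $S$ is integral over neither ring. The integral closure of a subring of a field is the intersection of the valuation rings containing it [AM, Corollary 5.22]. So there are Krull valuations $\mu_\pm$ of the fraction field of $S$ such that $\mu_\pm$ is non-negative on $S_\pm$ but not on $S$. Restricting $\mu_+$ and $\mu_-$ to $R\otimes1$ and $1\otimes R$ gives four valuations of $R$.

Call a valuation $\nu$ of $R$ *polar* if it takes a negative value. A non-polar valuation vanishes on $\Gamma$. A polar valuation has one of five types.

* *Type $\infty$:* $\nu(t)<0$. Then $\nu(f_i)=\deg(f_i)\,\nu(t)$ for all $i$, since the $f_i$ are monic.
* *Type $i$, for $1\le i\le4$:* $\nu(t)\ge0$ and $\nu(f_i)>0$. Then $\nu(f_j)=0$ for $j\ne i$, since $f_i$ and $f_j$ generate the unit ideal of $\mathbb Z[t]$.

Some type does not occur among our four valuations. If type $\infty$ does not occur, put $\gamma=(f_1f_2f_3f_4)^{-1}$. Otherwise some type $j$ does not occur, and we put $\gamma=f_j^{\,r}\prod_{i\ne j}f_i^{-1}$, with $r$ so large that $\gamma$ has positive degree. In either case, $\nu(\gamma)<0$ for every polar $\nu$ among the four.

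Each of $\mu_\pm$ has at least one polar restriction, because $R\otimes1$ and $1\otimes R$ generate $S$. Hence $\mu_+(\gamma\otimes\gamma)<0$ and $\mu_-(\gamma\otimes\gamma)<0$. But $\gamma\otimes\gamma$ lies in $S_+$ or $S_-$. This contradiction proves the claim.

Say $S$ is finitely generated over $S_+$. The multiplication map $S\to R$ is onto and sends $\gamma\otimes\gamma$ to $\gamma^2$. So $R$ is also finitely generated over $\mathbb Z\Gamma_\chi$, and hence so is $B$. The case of $S_-$ is the same. Both assertions follow. ∎

## 3. The group $G$

Let $X=\operatorname{Hom}(R,\mathbb F_3)$ be the set of additive homomorphisms, with the topology of pointwise convergence. For $u\in R$ define $\ell_u:X\to\mathbb F_3$ by $\ell_u(x)=x(u)$. The group $\Gamma$ acts on $X$ by $(\gamma x)(u)=x(\gamma u)$, and on functions on $X$ by $\varphi^\gamma(x)=\varphi(\gamma x)$. Thus $\ell_u^{\,\gamma}=\ell_{\gamma u}$.

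The formula
$$(n,\,u,\,v\otimes v')\longmapsto n+\ell_u+\ell_v\ell_{v'}$$
defines a $\Gamma$-equivariant homomorphism from $B$ to the additive group of functions $X\to\mathbb F_3$. Let $K$ be its kernel and $\mathcal B$ its image. Let
$$\mathcal A=\{c+\ell_u: c\in\mathbb F_3,\ u\in R\}\le\mathcal B$$
be the subgroup of affine functions.

Let $C$ be the group of locally constant functions $X\to M$ under pointwise multiplication. A function $q\in\mathcal B$ defines an automorphism $[q]$ of $C$ by
$$\varphi^{[q]}(x)=\varphi(x)^{\sigma^{q(x)}} .$$
We have $[q+q']=[q][q']$ and $\gamma^{-1}[q]\gamma=[q^\gamma]$. So $Q$ acts on $C$, and we define
$$G=C\rtimes Q .$$
Both $C$ and $Q$ are torsion-free and metabelian. Thus $G$ is torsion-free and metabelian-by-metabelian.

**Periodic points are dense in $X$.** Call $x\in X$ periodic if its $\Gamma$-orbit is finite. The ring $\bar R=R/3R$ is a localization of $\mathbb F_3[t]$ at one non-zero polynomial. It is infinite-dimensional, so $X$ is infinite.

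A finite subspace of $\bar R$ embeds in the finite ring $\bar R/p\bar R$ for all but finitely many irreducible $p\in\mathbb F_3[t]$. So every linear functional on that subspace extends to some $x\in X$ vanishing on an ideal of finite index. The functionals vanishing on such an ideal form a finite $\Gamma$-invariant set, so $x$ is periodic.

**Virtual retractions.** Choose distinct periodic points $x_1,\dots,x_n$. Let $\Gamma_0$ be the intersection of their stabilizers. Let $B_0$ consist of the elements of $B$ whose associated function vanishes at every $x_k$. Then $B_0$ is $\Gamma_0$-invariant, and $G_0=C\rtimes(B_0\rtimes\Gamma_0)$ has finite index in $G$.

The group $B_0\rtimes\Gamma_0$ does not change the values of elements of $C$ at the $x_k$. So there is a homomorphism
$$\rho:G_0\to M^n$$
that kills $B_0\rtimes\Gamma_0$ and sends $\varphi\in C$ to $(\varphi(x_1),\dots,\varphi(x_n))$. It has a homomorphic section: choose disjoint clopen neighbourhoods of the $x_k$, and use functions that are constant on each of them and trivial elsewhere.

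Hence $\rho^{-1}(\mathbb Z^{3n})$ has finite index in $G$ and retracts onto $\mathbb Z^{3n}$, and so onto $\mathbb Z^n$. Its $j$th Betti number is at least $\binom{3n}{j}$.

**Residual finiteness.** An element outside $C$ survives in $Q$. This group is finitely generated and metabelian, hence residually finite by P. Hall's theorem (see [LR]). A non-trivial $\varphi\in C$ is non-trivial at some periodic point, so it survives under a map $\rho:G_0\to M$ as above. Since $M$ is residually finite, $\varphi$ lies outside a subgroup of finite index in $G$.

To prove Theorem 1, it remains to show that $G$ is finitely presented.

## 4. Finite presentability

### 4.1 The presentation

Let $e_0,e_1,e_2:M\to M^3$ be the coordinate inclusions, and put $e(m)=e_0(m)e_1(m)e_2(m)$. Define $\widetilde G$ as the quotient of the free product $M^3*Q$ by the following relations. Here $m\in M$, $i\in\{0,1,2\}$, and triples denote elements of $B$.

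* **(R1)** $\Gamma$ commutes with $e(m)$.
* **(R2)** $K$ commutes with $e(m)$.
* **(R3)** $e_i(m)^{(1,0,0)}=e_i(m^\sigma)$ and $e_i(m)^{(0,1,0)}=e_i(m^{\sigma^i})$.
* **(R4)** $(0,\,-iv,\,1\otimes v)$ commutes with $e_i(m)$, for $v\in\{1,t\}$.

It suffices to impose these for $m\in\{\alpha,\beta\}$, and to impose (R1) for the four generators of $\Gamma$. Given (R1), it suffices to impose (R2) for generators of $K$ as a $\mathbb Z\Gamma$-module. Finitely many are enough, because $B$ is finitely generated and $\mathbb Z\Gamma$ is Noetherian. By Lemma 5, $\widetilde G$ is finitely presented.

Define $\pi:\widetilde G\to G$ to be the identity on $Q$, and to send $e_i(m)$ to the function equal to $m$ on $\{\ell_1=i\}$ and trivial elsewhere. The relations hold in $G$. For (R4), note that the element in question gives the function $(\ell_1-i)\ell_v$. We will show that $\pi$ is an isomorphism.

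From now on, $e$ and the $e_i$ take values in $\widetilde G$. Let $N$ be the subgroup generated by the $Q$-conjugates of the groups $e_i(M)$. Then $\widetilde G=N\rtimes Q$, and we must show that $\pi$ maps $N$ isomorphically onto $C$.

By Lemma 3 and (R3), $N$ is generated by the $Q$-conjugates of $e(M)$. Since $K$ is normal in $Q$, relation (R2) shows that $K$ centralizes $N$. Therefore $\mathcal B=B/K$ acts on $N$. We again write $[q]$ for the automorphism given by $q\in\mathcal B$. These automorphisms commute and have order dividing 3. We say that $q$ *fixes* a subgroup if $[q]$ fixes it pointwise.

For $u\in\Gamma$ and $i\in\mathbb F_3$, put
$$e_{u,i}(m)=e_i(m)^u,\qquad M_{u,i}=e_{u,i}(M),\qquad D_u=\langle M_{u,0},M_{u,1},M_{u,2}\rangle .$$
The following facts hold for $u=1$ by the definitions, (R3) and Lemma 3. Conjugating by $u$ and using (R1) gives them in general.

* **(F1)** The three groups $M_{u,i}$ commute with each other, and $e(m)=e_{u,0}(m)e_{u,1}(m)e_{u,2}(m)$.
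* **(F2)** $D_u$ is generated by the groups $e(M)^{[k\ell_u]}$, $k\in\mathbb F_3$.
* **(F3)** The function $\ell_u-i$ fixes $M_{u,i}$. The constant function 1 acts by $e_{u,i}(m)^{[1]}=e_{u,i}(m^\sigma)$.
* **(F4)** $\pi(e_{u,i}(m))$ equals $m$ on $\{\ell_u=i\}$ and is trivial elsewhere.

Call a pair $(u,v)\in\Gamma\times R$ **good** if $(\ell_u-i)\ell_v$ fixes $M_{u,i}$ for every $i\in\mathbb F_3$. Three properties are immediate:

* for fixed $u$, the $v$ for which $(u,v)$ is good form an additive subgroup of $R$;
* if $(u,v)$ is good and $\gamma\in\Gamma$, then $(\gamma u,\gamma v)$ is good;
* $(1,1)$ and $(1,t)$ are good, by (R4).

### 4.2 All pairs are good

**Lemma 6.** *Let $u\in\Gamma$. Let $V$ be an additive subgroup of $R$ such that $(u,v)$ is good for all $v\in V$, and put $\mathcal W=\{c+\ell_v:c\in\mathbb F_3,\ v\in V\}$. Define*
$$L_i=\langle M_{u,i}^{[w]}:w\in\mathcal W\rangle,\qquad L=\langle L_0,L_1,L_2\rangle .$$

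(a) *For $w,w'\in\mathcal W$, the automorphism $[w+\ell_uw']$ preserves $L_i$ and agrees on it with $[w+iw']$.*

(b) *The groups $L_0,L_1,L_2$ commute with each other.*

(c) *Suppose that $z_i\in L_i$ and $z_0z_1z_2=1$. Then each $z_i$ is central in $L$, and*
$$z_i^3=z_i\,z_i^{[w]}\,z_i^{[2w]}\qquad\text{for all }w\in\mathcal W .$$

*Proof.* (a) By hypothesis and (F3), the function $(\ell_u-i)w'$ fixes $M_{u,i}$. Since $\mathcal B$ is abelian, it fixes $L_i$. Also $\mathcal W$ preserves $L_i$ by definition.

(b) Let $i\ne j$ and $w_1,w_2\in\mathcal W$. Choose $w,w'\in\mathcal W$ with $w+iw'=w_1$ and $w+jw'=w_2$. Apply $[w+\ell_uw']$ to the commuting groups $M_{u,i}$ and $M_{u,j}$. By (a), this shows that $M_{u,i}^{[w_1]}$ and $M_{u,j}^{[w_2]}$ commute.

(c) Let $\{i,j,k\}=\mathbb F_3$. The element $z_i$ lies in both $L_i$ and $L_jL_k$, so it is central by (b). Write the centre of $L$ additively. To the equation $z_0+z_1+z_2=0$ apply the product of commuting operators
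$$\big([(\ell_u-j)w]-\mathrm{id}\big)\big([(\ell_u-k)w]-\mathrm{id}\big).$$
By (a), this kills $z_j$ and $z_k$. Since $\{i-j,i-k\}=\{1,2\}$, it acts on $z_i$ as
$$([w]-\mathrm{id})([2w]-\mathrm{id})=3\,\mathrm{id}-(\mathrm{id}+[w]+[2w]).$$
This proves the formula. ∎

**Lemma 7.** *If $u,v\in\Gamma$ and $(u,v)$ is good, then $(v,u)$ is good.*

*Proof.* Apply Lemma 6 with $V=\mathbb Zv$. The group $L$ contains $e(M)$ by (F1), and it is invariant under $[\ell_v]$. By (F2), it contains $D_v$. Let $\Omega$ be the characteristic subgroup of $L$ consisting of the central elements $z$ with $z^3=1$.

Fix $j\in\mathbb F_3$ and put $w=\ell_v-j\in\mathcal W$. We must show that $\ell_uw$ fixes $M_{v,j}$.

Let $g\in M_{v,j}$. Write $g=h_0h_1h_2$ with $h_i\in L_i$, and put $z_i=h_i^{-1}h_i^{[w]}\in L_i$. By (F3), $g^{[w]}=g$, so $z_0z_1z_2=1$. Lemma 6(c) shows that $z_i$ is central and that
$$z_i^3=z_i\,z_i^{[w]}\,z_i^{[2w]}=h_i^{-1}h_i^{[3w]}=1 .$$
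Thus $[w]$ fixes each $h_i$ modulo $\Omega$. By Lemma 6(a),
$$g^{[\ell_uw]}=h_0\,h_1^{[w]}\,h_2^{[2w]}\equiv g\pmod\Omega .$$
Since $\Omega$ is central, $g\mapsto g^{-1}g^{[\ell_uw]}$ is a homomorphism $M_{v,j}\to\Omega$. It is trivial, because $H_1(M)$ is killed by 4 and $\Omega$ is killed by 3. ∎

**Corollary 8.** *Every pair in $\Gamma\times R$ is good.*

*Proof.* The set $T=\{v\in R:(1,v)\text{ is good}\}$ is an additive subgroup containing $1$ and $t$. If $\gamma\in T\cap\Gamma$, then $(\gamma,1)$ is good by Lemma 7, and hence so is $(1,\gamma^{-1})$. Lemma 4 gives $T=R$. Translating by $\Gamma$ finishes the proof. ∎

So Lemma 6 applies to every $u\in\Gamma$ and every additive subgroup $V\le R$.

### 4.3 Identifying the group

Since $\Gamma$ generates $R$ additively, we can choose $u_1,u_2,\ldots\in\Gamma$ mapping to a basis of $R/3R$. The coordinates $\ell_{u_k}$ identify $X$ with $\mathbb F_3^{\mathbb N}$.

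Let $\mathcal A_n$ be the span of the constants and $\ell_{u_1},\dots,\ell_{u_n}$. Let $C_n\le C$ consist of the functions depending only on the first $n$ coordinates. Thus $C_n$ is a direct product of copies of $M$ indexed by $\mathbb F_3^n$. We have $\mathcal A=\bigcup\mathcal A_n$ and, by compactness, $C=\bigcup C_n$. Put
$$N_n=\langle e(M)^{[w]}:w\in\mathcal A_n\rangle .$$

**Proposition 9.** *We have $N=\bigcup N_n$, and $\pi$ maps each $N_n$ isomorphically onto $C_n$.*

*Proof.* **Step 1: the union.** The group $N_\infty=\bigcup N_n$ is the smallest $\mathcal A$-invariant subgroup containing $e(M)$. It is $\Gamma$-invariant by (R1).

For $u\in\Gamma$, apply Lemma 6 with $\mathcal W=\mathcal A$. The resulting group $L$ is the smallest $\mathcal A$-invariant subgroup containing $D_u$. By (F1) and (F2), $L=N_\infty$. By Lemma 6(a), $N_\infty$ is therefore invariant under $\ell_u\mathcal A$.

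The sets $\ell_u\mathcal A$ for $u\in\Gamma$, together with $\mathcal A$, span $\mathcal B$. Hence $N_\infty$ is $Q$-invariant. It contains $e(M)$, so $N_\infty=N$.

**Step 2: setting up the induction.** We have $N_0=e(M)$, and $\pi\circ e:M\to C_0$ is an isomorphism. This settles $n=0$.

Assume that $\pi:N_n\to C_n$ is an isomorphism. Apply Lemma 6 with $u=u_{n+1}$ and $\mathcal W=\mathcal A_n$. By (F2), $L\subseteq N_{n+1}$. Conversely, $L$ contains $e(M)$ and is $\mathcal A_{n+1}$-invariant by Lemma 6(a). So
$$N_{n+1}=L=L_0L_1L_2 .$$

For $\varphi\in C_n$, let $r_i(\varphi)$ equal $\varphi$ on $\{\ell_u=i\}$ and be trivial elsewhere. Each $r_i$ is an injective $\mathcal A_n$-equivariant homomorphism, and
$$C_{n+1}=r_0(C_n)\times r_1(C_n)\times r_2(C_n).$$
By (F4),
$$\pi\big(e_{u,i}(m)^{[w]}\big)=r_i\big(\pi(e(m)^{[w]})\big)\qquad(m\in M,\ w\in\mathcal A_n).\tag{2}$$
Hence $\pi(L_i)=r_i(C_n)$. It remains to prove that $Z_i=L_i\cap\ker\pi$ is trivial for each $i$.

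**Step 3: the kernel is central.** Let $z\in Z_i$. Write $z=\prod_s e_{u,i}(m_s)^{[w_s]}$ with $m_s\in M$ and $w_s\in\mathcal A_n$. For each $j\in\mathbb F_3$ put
$$z_j=\prod_s e_{u,j}(m_s)^{[w_s]}\in L_j ,$$
so that $z_i=z$. By (F1) and Lemma 6(b),
$$z_0z_1z_2=\prod_s e(m_s)^{[w_s]}\in N_n .$$
By (2), $r_i(\pi(z_0z_1z_2))=\pi(z)=1$. The induction hypothesis gives $z_0z_1z_2=1$.

Lemma 6(c) now shows that $Z_i$ is central in $L_i$. It also shows that, in additive notation,
$$\mathrm{Tr}_w:=\mathrm{id}+[w]+[2w]\quad\text{acts on } Z_i \text{ as multiplication by }3\qquad(w\in\mathcal A_n).\tag{3}$$

**Step 4: the kernel is trivial.** The five-term sequence of the central extension $1\to Z_i\to L_i\to C_n\to1$ gives an exact sequence
$$H_2(C_n)\longrightarrow Z_i\longrightarrow H_1(L_i).$$
By naturality, this is a sequence of $\mathcal A_n$-modules. We show that both maps are zero.

The group $L_i$ is generated by the images of the homomorphisms $m\mapsto e_{u,i}(m)^{[w]}$. By (F3), each of these intertwines $\sigma$ with $[1]$. By (1), $H_1(L_i)$ is therefore killed by 4 and by $\mathrm{Tr}_1$. By (3), the image of $Z_i$ in $H_1(L_i)$ is killed by 3 and by 4, so it is zero.

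Since $H_2(M)=0$, the Künneth formula gives
$$H_2(C_n)=\bigoplus_{\{x,y\}}H_1(M)\otimes H_1(M),$$
where the sum is over unordered pairs of distinct points of $\mathbb F_3^n$. A function $w\in\mathcal A_n$ acts on the summand for $\{x,y\}$ as $\sigma^{w(x)}\otimes\sigma^{w(y)}$.

Choose $w\in\mathcal A_n$ with $w(x)=0$ and $w(y)=1$. By (1), this summand is killed by 4 and by $\mathrm{Tr}_w$. By (3), its image in $Z_i$ is killed by 3 and by 4, so it is zero. This holds for every summand.

Thus $Z_i=1$, which completes the induction. ∎

By Proposition 9, $\pi:\widetilde G\to G$ is an isomorphism. So $G$ is finitely presented, and **Theorem 1 is proved.** ∎

## 5. Proof of Theorem 2

The idea is to count rational representations with finite image by their invariant symmetric forms. Modulo 2, symmetric forms are almost alternating, and alternating forms are controlled by $H_2$. Write $b_1(S)=\dim H_1(S;\mathbb Q)$.

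**Step 1: reduction to abelian $N$.** This step is essentially [BK, Proposition 6.2]. Let $S\le E$ have finite index, and choose $N_0\le S\cap N$ normal and of finite index in $N$. The group $N/N_0'$ is nilpotent and virtually abelian. Its quotient by its torsion subgroup is abelian, because roots are unique in torsion-free nilpotent groups. So $N'/N_0'$ is a torsion group.

Every homomorphism $S\to\mathbb Q$ therefore kills $S\cap N'$, and $b_1(S)=b_1(SN'/N')$. We may thus replace $E$ by $E/N'$. We then have an extension
$$1\to A\to E\to P\to1$$
with $A$ abelian, $P$ virtually polycyclic, and $H_2(E;\mathbb F_2)$ finite.

Since $E$ is finitely generated and $P$ is finitely presented, $A$ is a finitely generated $\mathbb ZP$-module. The ring $\mathbb ZP$ is Noetherian by a theorem of P. Hall (see [LR]). Consequently every finitely generated $\mathbb F_2P$-module $W$ has a resolution by finitely generated free modules, and all the groups $H_j(P;W)$ are finite.

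**Step 2: alternating forms.** Consider the Lyndon–Hochschild–Serre spectral sequence with coefficients in $\mathbb F_2$. Its term in position $(0,2)$ is the group of coinvariants $H_2(A;\mathbb F_2)_P$. The only differentials reaching this position come from $H_2(P;A/2A)$ and from a subgroup of $H_3(P;\mathbb F_2)$. Both groups are finite. What survives embeds in the finite group $H_2(E;\mathbb F_2)$. Hence $H_2(A;\mathbb F_2)_P$ is finite.

There is a natural isomorphism $H_2(A)\cong\bigwedge^2A$ [Br, V.6.4]. The universal coefficient theorem thus gives an exact sequence of $P$-modules
$$0\to\textstyle(\bigwedge^2A)\otimes\mathbb F_2\to H_2(A;\mathbb F_2)\to A[2]\to0,$$
where $A[2]=\{a\in A:2a=0\}$. This last module is finitely generated, so $H_1(P;A[2])$ is finite. It follows that $((\bigwedge^2A)\otimes\mathbb F_2)_P$ is finite. In other words, there are only finitely many $P$-invariant alternating bilinear forms $A\times A\to\mathbb F_2$.

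**Step 3: symmetric forms.** Let $\mathcal S$ be the space of $P$-invariant symmetric bilinear forms $A\times A\to\mathbb F_2$. For $\omega\in\mathcal S$, the function $a\mapsto\omega(a,a)$ is additive and $P$-invariant. This defines a linear map
$$\mathcal S\to\operatorname{Hom}_P(A,\mathbb F_2).$$
Its target is finite, and its kernel consists of alternating forms. So $d=\dim_{\mathbb F_2}\mathcal S$ is finite.

**Step 4: counting simple summands.** Let $U$ be a normal subgroup of finite index in $P$. Let $\Lambda_U$ be the group of coinvariants $A_U$ modulo its torsion subgroup. This is a free abelian group of finite rank on which $P/U$ acts. Write $V_U=\Lambda_U\otimes\mathbb Q$ as a direct sum of $\lambda(U)$ simple modules. We claim that $\lambda(U)\le d$.

Let $\Phi$ be the free abelian group of $P$-invariant symmetric bilinear forms $\Lambda_U\times\Lambda_U\to\mathbb Z$. By averaging over $P/U$, each simple summand of $V_U$ carries an invariant positive definite rational form. Extend these forms by zero on the other summands and clear denominators. The resulting elements of $\Phi$ are linearly independent, so $\operatorname{rank}\Phi\ge\lambda(U)$.

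Reducing modulo 2 and pulling back along the surjection $A\to\Lambda_U$ gives a homomorphism $\Phi\to\mathcal S$. Its kernel is $2\Phi$, since half of an even-valued form in $\Phi$ is again in $\Phi$. Thus $\operatorname{rank}\Phi\le d$, which proves the claim.

Choose $U_0$ with $\lambda(U_0)$ maximal. For any $U$, the surjection $V_{U\cap U_0}\to V_{U_0}$ is then an isomorphism. Since $V_{U\cap U_0}$ also maps onto $V_U$, we get $\dim V_U\le\dim V_{U_0}$.

**Step 5: the bound.** Let $S\le E$ have finite index, with image $\bar S$ in $P$. Choose $U\le\bar S$ normal and of finite index in $P$. Since $(A\cap S)\otimes\mathbb Q=A\otimes\mathbb Q$, there is an exact sequence
$$(A\otimes\mathbb Q)_{\bar S}\to H_1(S;\mathbb Q)\to H_1(\bar S;\mathbb Q)\to0 .$$
The first term is a quotient of $V_U$. The dimension of $H_1(\bar S;\mathbb Q)$ is at most the Hirsch length $h(P)$. Hence
$$b_1(S)\le\dim V_{U_0}+h(P),$$
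and this bound does not depend on $S$. ∎

## 6. Remarks

**The prime 2 is essential in Theorem 2.** Let the infinite dihedral group $P$ act on the set $\mathbb Z$ by the maps $n\mapsto k\pm n$. Let $A$ be the integral permutation module, and put $E=A\rtimes P$. Any two points of $\mathbb Z$ are swapped by an element of $P$. So for every field $F$ of characteristic other than 2 we have $H_2(A;F)_P=0$, and the spectral sequence shows that $H_2(E;F)$ is finite-dimensional. But $E$ contains $\mathbb Z\wr\mathbb Z$ with index 2, so $\mathrm{vb}_1(E)=\infty$.

**Diffuse groups.** Kionke and Raimbault asked whether there is a finitely presented, torsion-free, residually finite group that is not virtually diffuse. Ng [Ng] gave finitely generated examples and recorded the finitely presented case as open. His argument shows that $G$ is a finitely presented example.

Indeed, $C$ contains a direct sum of infinitely many copies of $M$. A homomorphism from $G$ to a finite group of order $r$ restricts to the same map on some $r$ of these copies, and so kills their diagonal. Thus every subgroup of finite index in $G$ contains a copy of $M$. By Promislow [Pr], $M$ does not have unique products, so it is not diffuse.

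**Remaining cases.** The conjecture holds in derived length 2 by [BK] and fails in derived length 4 by Theorem 1. This paper does not decide derived length 3, nor the case of arbitrary finitely presented nilpotent-by-polycyclic groups.
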